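\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Si}{{\mathbb S}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\begin{document}

\title{The Strong Szeg\H o Limit Theorem on Spheres of All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we prove a strong Szeg\H o limit theorem on the unit sphere of every dimension. The role of the Toeplitz determinants is played by the partition functions of the logarithmic gas. The first of these is the integral in the inequalities of Onofri and Beckner, and the second is the determinant in the inequality of Chang and Gui. At every temperature, their normalized logarithms converge to Beckner's conformally invariant energy, with a $Q$-curvature correction when the metric is not round. Thus the fluctuations of the gas are governed by the log-correlated Gaussian field in all dimensions. On the round sphere we show that this remains true at every scale above the distance between particles. For inverse temperatures below twice the dimension, we also find the optimal Moser-Trudinger constant of each member of the sequence.
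\end{abstract}

\section{Introduction}

Let $\Si^n\subset\R^{n+1}$ be the unit sphere, with volume form $d\omega$ of total mass one. Let $P_n$ be the conformally covariant operator which multiplies spherical harmonics of degree $k$ by $k(k+1)\cdots(k+n-1)$, and put
\[
\calE(u,v)=\frac1{(n-1)!}\int_{\Si^n}uP_nv\,d\omega,\qquad \calE(u)=\calE(u,u).
\]
On $\Si^2$ this is the Dirichlet integral. The sharp form of the Moser-Trudinger inequality is
\begin{equation}\label{beckner}
\log\int_{\Si^n}e^ud\omega-\int_{\Si^n}u\,d\omega\le\frac1{2n}\calE(u).
\end{equation}
It is due to Lebedev and Milin for $n=1$, to Onofri \cite{On} for $n=2$, and to Beckner \cite{Bec} in general. The work of Chang and Yang \cite{CY} led to the conjecture that the constant can be halved when $e^ud\omega$ has its center of mass at the origin. This was proved by Gui and Moradifam \cite{GM} for $n=2$, and recently by Gui, Li, Wei and Ye \cite{GLWY} for $n\ge3$. Chang and Gui \cite{CG} obtained a sharp inequality on $\Si^2$ in which the center of mass is free:
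\begin{equation}\label{cg}
\log\Big[\Big(\int_{\Si^2}e^ud\omega\Big)^2-\Big|\int_{\Si^2}xe^ud\omega\Big|^2\Big]-2\int_{\Si^2}u\,d\omega\le\frac13\calE(u).
\end{equation}

On the circle, the left sides of \eqref{beckner} and \eqref{cg} begin an infinite sequence. If $D_N(e^u)$ is the $N\times N$ Toeplitz determinant with symbol $e^u$, then $\log D_N(e^u)-N\int u\,d\omega$ increases to $\frac12\calE(u)$; see \cite{GS}. The value of the limit is the strong Szeg\H o theorem. This sequence motivated \cite{CG}, whose last section takes a first step toward a Szeg\H o theorem on $\Si^2$.

In dimension two the sequence can be continued by Toeplitz determinants on spaces of holomorphic sections, as proposed by Fang \cite{Fa}. Berman \cite{B1} proved a sharp inequality for each of them, the second being \eqref{cg}. Their limit was found by Rider and Vir\'ag \cite{RV} and Berman \cite{B2}. These results depend on the complex structure. Another candidate, the determinant of $e^u$ on spherical harmonics of bounded degree, was studied by Okikiolu \cite{Ok} on $\Si^2$ and $\Si^3$. It leads to the $H^{1/2}$ norm, which does not control exponentials when $n\ge2$. This leaves the following question.

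\medskip
\noindent{\bf Question A.} Is there a strong Szeg\H o theorem on $\Si^n$, for a sequence that begins with the left sides of \eqref{beckner} and \eqref{cg} and has the energy $\calE$ as its limit?
\medskip

We answer this affirmatively for all $n$ in Theorem \ref{main}. Theorem \ref{meso} extends the Gaussian limit to small scales, and Theorem \ref{constants} gives the optimal constant at each stage of the sequence.

\section{A Szeg\H o Type Limit Theorem}

For $\beta>0$ define
\[
Z_N(f)=\int_{(\Si^n)^N}\prod_{i<j}|x_i-x_j|^\beta\prod_{i=1}^Nf(x_i)\,d\omega(x_i),\qquad D_N(f)=\frac{Z_N(f)}{Z_N(1)}.
\]
For $\beta=2$ and $n=1,2$, Heine's formula identifies $D_N$ with the Toeplitz determinants of Szeg\H o and of Fang. For $\beta=2$ and every $n$, we have $D_1(f)=\int f\,d\omega$ and $D_2(f)=(\int f\,d\omega)^2-|\int xf\,d\omega|^2$.

The same definition can be made for a conformal metric $g=\rho^{2/n}g_{\Si^n}$, where $d\mu=\rho\,d\omega$ is a probability measure with smooth positive density. Let $G(x,y)=-\log|x-y|+{\rm const}$, normalized to have mean zero. We recall from \cite{Bec} that the operator with kernel $G$ inverts
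\[
P=\frac2{(n-1)!}P_n
\]
on functions of mean zero. With $V=G\rho$, put
\[
G_\mu(x,y)=G(x,y)-V(x)-V(y)+\int V d\mu,\qquad H=\sum_{i<j}G_\mu(x_i,x_j).
\]
Then $\int G_\mu(x,y)\,d\mu(y)=0$, so $G_\mu$ is the Green function belonging to $g$. Define
\[
D_N^\mu(f)=\int e^{-\beta H}\prod_i f(x_i)\,d\mu^{\otimes N}\Big/\int e^{-\beta H}d\mu^{\otimes N},
\]
so that $D_N^\omega=D_N$. The $Q$-curvature of $g$ is given by $\rho\,Q_g=(n-1)!+\frac1nP_n\log\rho$. We set
\[
b(u)=\int\Big(\frac{Q_g}{(n-1)!}-1\Big)u\,d\mu=\frac1n\calE(\log\rho,u)-\int u\,d(\mu-\omega).
\]
Our main theorem is the following.

\begin{theorem}\label{main}
Let $n\ge2$ and $\beta>0$. For every real $u\in C^\infty(\Si^n)$,
\[
\lim_{N\to\infty}\Big(\log D_N(e^u)-N\int u\,d\omega\Big)=\frac1\beta\calE(u).
\]
More generally, for every metric $g$ as above,
\[
\lim_{N\to\infty}\Big(\log D^\mu_N(e^u)-N\int u\,d\mu\Big)=\frac1\beta\calE(u)+b(u).
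\]
\end{theorem}

Let the points $x_i$ have law proportional to $e^{-\beta H}\mu^{\otimes N}$; this is the logarithmic gas. The theorem implies that $\sum u(x_i)-N\int u\,d\mu$, with no rescaling, converges in law to a Gaussian of mean $b(u)$ and variance $\frac2\beta\calE(u)$. For the round metric, this says that the potential of the gas converges to the log-correlated Gaussian field \cite{DRSV}.

On the circle the theorem for general $\beta$ is due to Johansson \cite{Jo}. The planar version was proved for $\beta=2$ by Ameur, Hedenmalm and Makarov \cite{AHM}. For all $\beta$ it was proved by Lebl\'e and Serfaty \cite{LS} and by Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY}. The later works \cite{Se,PS} concern the Coulomb kernel and more singular ones. When $n\ge3$ the logarithm has longer range than the Coulomb kernel, and to our knowledge the theorem is new there for every $\beta>0$.

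The strategy is as follows. As in \cite{Jo,AHM,LS,BBNY}, integration by parts gives the answer up to one term, which measures the shear stress in the gas. In the plane, this term is controlled through an expansion of the free energy. We show directly that it vanishes. The stress is encoded in a functional on the unit tangent bundle, similar to the defect measures of Tartar \cite{Ta} and G\'erard \cite{Ge}. Volume preserving maps cannot lower the mean energy at order $N$. We apply this to a map which is a small shear on most of a region and a large opposite shear on thin layers. Averaged over directions, the cost of a shear grows only logarithmically with its size, and this forces the stress to be zero. The idea is borrowed from the theory of elastic crystals \cite{CK,Fo}.

\medskip
We first fix notation. From now on $n\ge2$, and $c,C$ are positive constants independent of $N$ and of the points. Let $\vartheta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For distinct points $x_1,\dots,x_N$ put
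\[
\nu=\sum_i\delta_{x_i}-N\mu,\qquad \nu(\phi)=\int\phi\,d\nu,\qquad \calB(K)=\iint_{x\ne y}K\,d\nu\,d\nu .
\]
We write $\E_u$ for expectation under the probability measure proportional to $e^{-\beta H+\sum u(x_i)}\mu^{\otimes N}$. Let $\eta=\frac12N^{-1/n}$, ${\cal R}=\{2^j\eta:j\ge0\}\cap(0,2]$ and $\nu_r=(1-r^2\Delta)^{-n}\nu$, and define
\[
\Lambda=N+\#\{(i,j):i\neq j,\ |x_i-x_j|\le2\eta\}+\sum_{r\in\cal R}r^n\int\nu_r^2\,d\omega .
\]
The next two propositions are versions on the sphere of estimates familiar in Euclidean space; compare \cite{LS,NRS}.

\begin{proposition}\label{energy}
We have
\begin{equation}\label{two}
H+\frac N{2n}\log N\ge c\Lambda-CN,\qquad \log\int e^{-\beta H}d\mu^{\otimes N}\ge\frac{\beta N}{2n}\log N-CN.
\end{equation}
Consequently $\E_u\Lambda^2\le CN^2$, where $C$ depends on $u$ only through $\sup|u|$.
\end{proposition}

\noindent{\bf Proof.} For $0<s<1$, the Poisson kernel
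\[
p_s(x,y)=\frac{s(2-s)}{(s^2+(1-s)|x-y|^2)^{(n+1)/2}}
\]
has eigenvalue $(1-s)^k$ in degree $k$. Comparing eigenvalues gives
\begin{equation}\label{poisson}
G=\frac12\int_0^1(p_s-1)\frac{s^{n-1}}{1-s}\,ds .
\end{equation}
Let $G_\eta$ be the same integral with the extra factor $w(s)=\min\{1,(s/\eta)^{3n}\}$. Then $G=G_\eta+R-\int R\,d\omega$, where
\[
R=\frac12\int_0^\eta p_s\,(1-w(s))\frac{s^{n-1}}{1-s}\,ds\ge0 .
\]
We have $\int R\,d\omega\le C\eta^n$, and $R\ge c$ when $|x-y|\le2\eta$. Hence $\calB(G-G_\eta)$ is at least $c$ times the number of close pairs counted in $\Lambda$, minus $CN$.

On the diagonal, $G_\eta=\log(1/\eta)+O(1)$. Restricting the integral to $\frac1{4k}\le s\le\frac1{2k}$, we see that the eigenvalue of $G_\eta$ in degree $k\ge1$ is at least
\[
c\,k^{-n}\min\{1,(k\eta)^{-3n}\}\ \ge\ c\sum_{r\in\cal R}r^n\big(1+r^2k(k+n-1)\big)^{-2n}.
\]
Therefore $\calB(G_\eta)\ge c\sum_r r^n\int\nu_r^2d\omega-\frac Nn\log N-CN$. Since $2H=\calB(G)+O(N)$, the first inequality follows.

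For the second, we may assume that $N$ is large. Divide $\Si^n$ into $N$ sets $A_i$ with $\mu(A_i)=1/N$ and diameter at most $C\eta$; such partitions exist by \cite{GL}. Choose one point from each $A_i$, independently and with law $N\mu|_{A_i}$. As $\iint G_\mu\,d\mu\,d\mu=0$, the mean of $H$ is
\[
-\frac{N^2}2\sum_i\iint_{A_i\times A_i}G_\mu\,d\mu\,d\mu\le-\frac N{2n}\log N+CN.
\]
The configurations with one point in each set have measure $N!/N^N\ge e^{-N}$, so Jensen's inequality gives the claim. Together the two inequalities yield $\E_ue^{c\Lambda}\le e^{CN}$, which implies the last assertion. $\blacksquare$

\medskip
Let $\calK$ be the space of smooth functions $K(x,y)$, $x\ne y$, such that in local coordinates $K(x,x+tz)$ extends smoothly to $t=0$ for $|z|=1$. The value at $t=0$ defines a function $K^\flat(x,z)$ on nonzero tangent vectors, homogeneous of degree zero in $z$. Every smooth function $a$ of this kind is $K^\flat$ for some $K$. We use the norms
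\[
\|K\|=\max_{j\le4n}\sup_{x\neq y}|x-y|^j|\nabla^jK(x,y)|,\qquad \|a\|_\flat=\sup_x\|a(x,\cdot)\|_{C^{4n}(\{|z|=1\})}.
\]
Note that $\|a\|_\flat$ involves no derivatives in $x$.

\begin{proposition}\label{kernel}
If $\|K\|<\infty$, then $|\calB(K)|\le C\|K\|\Lambda$.
\end{proposition}

\noindent{\bf Proof.} With $d=|x-y|$, write $K=K_0+\sum_{r\in\cal R}K_r$, where
\[
K_0=\vartheta(d/\eta)K,\qquad K_r=(\vartheta(d/2r)-\vartheta(d/r))K.
\]
Expanding $\nu$, we bound $|\calB(K_0)|$ by $C\|K\|$ times the sum of $N$ and the number of close pairs. Next,
\[
\calB(K_r)=\iint\big[(1-r^2\Delta_x)^n(1-r^2\Delta_y)^nK_r\big]\nu_r(x)\nu_r(y)\,d\omega\,d\omega .
\]
The bracket is bounded by $C\|K\|$ and is supported in $d\le4r$. By Schur's test, $|\calB(K_r)|\le C\|K\|r^n\int\nu_r^2d\omega$. Summing over $r$ finishes the proof. $\blacksquare$

\begin{proposition}\label{compact}
Let $\Theta_N$ be linear functionals on $\calK$ with $|\Theta_N(K)|\le C\|K\|$. Assume that $\Theta_N(K)\to0$ whenever $K$ vanishes near the diagonal. Then, along a subsequence, $\Theta_N(K)\to\Theta(K^\flat)$ for all $K\in\calK$, where $\Theta$ is linear and $|\Theta(a)|\le C\|a\|_\flat$. The same holds for kernels supported in a fixed ball of $\R^n\times\R^n$.
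\end{proposition}

\noindent{\bf Proof.} In local coordinates, $K(x,y)-K^\flat(x,y-x)$ has derivatives of order $j$ of size $O(|x-y|^{1-j})$. Also, a derivative falling on the first argument of $K^\flat$ costs no factor $|x-y|^{-1}$. Hence
\[
\limsup_{\delta\to0}\|\vartheta(|x-y|/\delta)K\|\le C\|K^\flat\|_\flat .
\]
It follows that $\limsup_N|\Theta_N(K)|\le C\|K^\flat\|_\flat$. A diagonal argument over a countable dense set of functions $a$ gives the result. $\blacksquare$

\medskip
We now come to the key step.

\begin{proposition}\label{shear}
Let $\Omega\subset\R^n$ be a ball, with a Riemannian metric $\langle\,,\rangle_x$ that is smooth on its closure. Let $\Theta$ be a linear functional on the smooth functions $a(x,z)$ that are compactly supported in $x\in\Omega$ and homogeneous of degree zero in $z\ne0$. Assume that $|\Theta(a)|\le C\|a\|_\flat$, and that
\begin{equation}\label{quasi}
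\Theta\Big(\log\frac{|dT(x)z|_{T(x)}}{|z|_x}\Big)\le0
\end{equation}
for every diffeomorphism $T$ of $\Omega$ that preserves Lebesgue measure and is the identity outside a compact set. Then
\[
\Theta\big(\langle\Gamma(x)z,z\rangle_x/|z|_x^2\big)=0
\]
for every smooth, compactly supported field $\Gamma$ of trace-free matrices.
\end{proposition}

\noindent{\bf Proof.} Fix $\chi\in C_c^\infty(\Omega)$ and Euclidean orthonormal vectors $e,f$, and let $Sz=(f\cdot z)e$. Put
\[
W_S(t)=\log\frac{|z+t\chi(x)Sz|_x}{|z|_x},\qquad \varphi_S(t)=\Theta(W_S(t)).
\]
Since $S^2=0$, the matrix $I+t\chi S$ has inverse $I-t\chi S$. Thus $\varphi_S(t)$ is smooth in $t$ and $S$, and $\varphi_S(0)=0$. The matrices $S$ span all trace-free matrices, so it suffices to prove that $\varphi_S'(0)=0$.

Let $m$ be a smooth $1$-periodic function of mean zero, and choose a periodic $q$ with $q''=m$. For $\tau\in[0,1]$ and small $\epsilon>0$ define
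\[
\Psi=\epsilon^2\chi(x)\,q(\tau+f\cdot x/\epsilon),\qquad \psi=(\partial_f\Psi)e-(\partial_e\Psi)f .
\]
The field $\psi$ is divergence free, and
\[
\psi=O(\epsilon),\qquad f\cdot\psi=O(\epsilon^2),\qquad d\psi=\chi(x)\,m(\tau+f\cdot x/\epsilon)S+O(\epsilon).
\]
Along an orbit of $\psi$, the coefficient of $S$ therefore changes by $O(\epsilon)$ in unit time. So the time-one map $T$ satisfies, uniformly in $x$ and $\tau$,
\[
T(x)=x+O(\epsilon),\qquad dT(x)=I+\chi(x)\,m(\tau+f\cdot x/\epsilon)S+O(\epsilon).
\]
Insert $T$ in \eqref{quasi} and average over $\tau$. The errors are $O(\epsilon)$ in the norm $\|\cdot\|_\flat$, and the average removes the shift $f\cdot x/\epsilon$. Letting $\epsilon\to0$, we obtain
\[
\int_0^1\varphi_S(m(\tau))\,d\tau\le0 .
\]
By approximation, this holds for step functions $m$ of mean zero. Taking the two values $\delta>0$ and $-s<0$ gives $s\varphi_S(\delta)+\delta\varphi_S(-s)\le0$. As $\delta\to0$, we get
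\begin{equation}\label{weier}
\varphi_S'(0)\le-\varphi_S(-s)/s\qquad\hbox{for all }s>0 .
\end{equation}

Next let $w$ be a smooth probability density on $SO(n)$, and put $S_R=RSR^{-1}$. We claim that
\begin{equation}\label{loggrowth}
\Big\|\int W_{S_R}(-s)\,w(R)\,dR\Big\|_\flat\le C_w\log(2+s).
\end{equation}
Fix a unit vector $z_0$, write $z=R_0z_0$, and substitute $R=R_0R'$. The integral becomes
\[
\int\Big(\log|v|+\log\frac{|R_0(v/|v|)|_x}{|R_0z_0|_x}\Big)w(R_0R')\,dR',\qquad v=z_0-s\chi(x)S_{R'}z_0 .
\]
The vector $v$ does not depend on $R_0$, and $(1+Cs)^{-1}\le|v|\le1+Cs$. The second logarithm and the function $w(R_0R')$ have bounded derivatives of every order in $R_0$. This proves \eqref{loggrowth}.

Now average \eqref{weier} over the matrices $S_R$ and let $s\to\infty$. This gives $\int\varphi'_{S_R}(0)w(R)\,dR\le0$. Letting $w$ concentrate at the identity, we find $\varphi'_S(0)\le0$. Replacing $\chi$ by $-\chi$ gives the opposite inequality. $\blacksquare$

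\medskip
\noindent{\bf Proof of Theorem \ref{main}.} For a vector field $\psi$, let $\partial_\psi=\sum_i\psi(x_i)\cdot\nabla_{x_i}$ and $\dv_\mu\psi=\rho^{-1}\dv(\rho\psi)$. The derivative of $G_\mu$ along the flow of $\psi$ is
\[
L_\psi(x,y)=-\frac{(\psi(x)-\psi(y))\cdot(x-y)}{|x-y|^2}-(\psi\cdot\nabla V)(x)-(\psi\cdot\nabla V)(y).
\]
It belongs to $\calK$, and $L_\psi^\flat=-\langle\nabla_z\psi,z\rangle/|z|^2-2\psi\cdot\nabla V$. Put
\[
\xi(x)=\int L_\psi(x,y)\,d\mu(y)=-\int G_\mu(x,y)\dv_\mu\psi(y)\,d\mu(y).
\]
Since $\int\xi\,d\mu=0$, we have $\partial_\psi H=N\nu(\xi)+\frac12\calB(L_\psi)$. Change variables by the flow of $\psi$ and differentiate at time zero, which is allowed because $L_\psi$ is bounded. For every Lipschitz function $F$ of the points, this gives
\begin{equation}\label{ward}
\E_u\partial_\psi F=\E_u\Big[F\Big(\beta N\nu(\xi)+\frac\beta2\calB(L_\psi)-\sum_i(\dv_\mu\psi+\psi\cdot\nabla u)(x_i)\Big)\Big].
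\end{equation}
Given $\phi\in C^\infty(\Si^n)$, choose $\psi$ with $\dv(\rho\psi)=-P\phi$. Then $\xi-\phi$ is constant, and
\begin{equation}\label{pair}
\int\psi\cdot\nabla f\,d\mu=2\calE(f,\phi)\qquad\hbox{for all smooth }f.
\end{equation}

We first take $F=\nu(\phi)$ in \eqref{ward}. By Proposition \ref{kernel},
\[
N\,\E_u\nu(\phi)^2\le CN+C\,\E_u(|\nu(\phi)|\Lambda).
\]
The Cauchy-Schwarz inequality and Proposition \ref{energy} then give
\begin{equation}\label{var}
\E_u\nu(\phi)^2\le C_\phi ,
\end{equation}
uniformly for $u$ in bounded subsets of $C^1$.

Now let $\Theta_N(K)=N^{-1}\E_u\calB(K)$, so that $|\Theta_N(K)|\le C\|K\|$. If $K$ is smooth across the diagonal, then
\begin{equation}\label{smooth}
\Theta_N(K)\to-\int K(x,x)\,d\mu(x).
\end{equation}
Indeed, for $K=\phi_1(x)\phi_2(y)$ we have $\calB(K)=\nu(\phi_1)\nu(\phi_2)-\sum_iK(x_i,x_i)$, and \eqref{var} applies. Finite sums of such products are dense in $C^{4n}$. By Proposition \ref{compact}, every subsequence has a further subsequence along which $\Theta_N(K)\to\Theta(K^\flat)$.

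Let $T$ be a diffeomorphism preserving $\mu$, and put
\[
K_T(x,y)=G_\mu(Tx,Ty)-G_\mu(x,y).
\]
Then $K_T\in\calK$ and $\int K_T(x,y)\,d\mu(y)=0$. So applying $T$ to all the points changes $H$ by $\frac12\calB(K_T)$, and a change of variables gives
\begin{equation}\label{invariance}
\E_u\exp\Big(-\frac\beta2\calB(K_T)+\nu(u\circ T-u)\Big)=1 .
\end{equation}
By Jensen's inequality and \eqref{var}, $\Theta(K_T^\flat)\ge0$. Here
\[
K_T^\flat=-\log\frac{|dT(x)z|}{|z|}-2(V\circ T-V),
\]
and $\Theta(V\circ T-V)=0$ by \eqref{smooth}. Thus \eqref{quasi} holds in any coordinate ball in which $\mu$ is Lebesgue measure. Such balls cover the sphere, as one sees by replacing one coordinate with a primitive of the density.

By Proposition \ref{shear} and a partition of unity, the trace-free part of $\nabla\psi$ does not contribute to $\Theta(L_\psi^\flat)$. Using \eqref{smooth} and \eqref{pair}, we obtain
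\[
\Theta(L_\psi^\flat)=\int\Big(\frac1n\dv\psi+2\psi\cdot\nabla V\Big)d\mu=-\frac2n\calE(\log\rho,\phi)+4\calE(V,\phi)=-2b(\phi).
\]
This value does not depend on the subsequence, so $\Theta_N(L_\psi)\to-2b(\phi)$.

Finally take $F=1$ in \eqref{ward} and divide by $\beta N$. By \eqref{var} and \eqref{pair},
\[
\E_u\nu(\phi)\to\frac2\beta\calE(u,\phi)+b(\phi).
\]
Since
\[
\log D^\mu_N(e^u)-N\int u\,d\mu=\int_0^1\E_{tu}\nu(u)\,dt,
\]
the theorem follows from \eqref{var} and dominated convergence. $\blacksquare$

\begin{remark}\rm
The proof also applies at zero temperature. For a minimizer of $H$, the trial configurations in Proposition \ref{energy} give $\Lambda\le CN$. The identity $\partial_\psi H=0$ replaces \eqref{ward}, and the inequality $\calB(K_T)\ge0$ replaces \eqref{invariance}. Hence $\nu(\phi)\to b(\phi)$. In particular, points maximizing $\prod_{i<j}|x_i-x_j|$ on $\Si^n$ integrate every smooth function with error $o(1/N)$.
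\end{remark}

\section{Fluctuations at Small Scales}

In this section $\mu=\omega$ and $\E=\E_0$. Fix $o\in\Si^n$, and let $\Pi$ be the stereographic projection from $-o$. For $\phi\in C_c^\infty(\R^n)$ put $u_\ell(x)=\phi(\Pi(x)/\ell)$. By conformal invariance, $\calE(u_\ell)$ does not depend on $\ell$.

\begin{theorem}\label{meso}
Let $n\ge2$ and $\beta>0$. Then $\E|\nu(u_\ell)|\le C$ for all $N$ and all $0<\ell\le1$. If $\ell_N\to0$ and $N\ell_N^n\to\infty$, then $\nu(u_{\ell_N})$ converges in law to a centered Gaussian of variance $\frac2\beta\calE(u_1)$.
\end{theorem}

The condition $N\ell_N^n\to\infty$ is necessary, since $\nu(u_\ell)\ge-CN\ell^n$ when $\phi\ge0$.

Let $B_r=\{x:|x-o|\le r\}$ and $\zeta_r(x)=\vartheta(|x-o|/r)$. For $\eta\le r\le2$, we call a smooth function $f$ an {\it $r$-bump of order $k$} if it is supported in $B_r$ and $r^j|\nabla^jf|\le1$ for $j\le k$. For $r>2$ the term means a $2$-bump. A vector field $\psi$ is an $r$-bump if $\psi/r$ satisfies the same conditions. For such a field put
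\[
M=Nr^n,\qquad \xi_\psi=-r^{-n}G(\dv\psi),\qquad Y(\psi)=\nu(\xi_\psi).
\]
Since $G$ commutes with rotations and $|\nabla G|\le C/|x-y|$, we have $r^j|\nabla^j\xi_\psi|\le C$ up to the order of $\psi$.

If $K$ is supported in $B_r\times B_r$, the proof of Proposition \ref{kernel} uses only the points and the values of $\nu_s$, $s\in\cal R$, that lie in $B_r$. The law of the gas is rotation invariant, so Proposition \ref{energy} gives
\begin{equation}\label{local}
\E|\calB(K)|\le C\|K\|Nr^n,\qquad \E\,\nu(f)^2\le CNr^n .
\end{equation}
Here $f$ is any $r$-bump of order $4n$, and the second bound follows from the first with $K=f\otimes f$.

The operator $P$ is nonlocal when $n$ is odd. The following decomposition deals with this.

\begin{proposition}\label{decomp}
Let $f$ be an $r$-bump of order $k+2n$. Then $Pf$ is a finite sum
\[
Pf=-\sum_{j\ge0}c_jr_j^{-n}\dv\psi_j,\qquad r_j=\min\{C2^jr,2\},\quad |c_j|\le C_k2^{-jn},
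\]
where $\psi_j$ is an $r_j$-bump of order $k$. The fields $c_j\psi_j$ do not depend on $k$. In particular $\nu(f)=\sum_jc_jY(\psi_j)$.
\end{proposition}

\noindent{\bf Proof.} We have $P_n^2=\prod_{i=0}^{n-1}(-\Delta+i(n-1-i))$, a differential operator, and $Pf=GP^2f$. It follows that
\[
|\nabla^iPf(x)|\le Cr^n(r+|x-o|)^{-2n-i}\qquad(i\le k).
\]
For $x\in B_{2r}$, one sees this by commuting with rotations and using that $P^2f$ has mean zero. For other $x$, one moves $P^2$ onto $G$.

Put $F_{-1}=0$ and $F_j=(Pf-m_j)\zeta_{2^jr}$, where the constant $m_j$ is chosen so that $F_j$ has mean zero. Since $Pf$ has mean zero, $m_j=O(2^{-jn}(2^jr)^{-n})$, and $F_j=Pf$ once $2^jr\ge2$. Thus $F_j-F_{j-1}$ has mean zero, and it is $O(2^{-jn}(2^jr)^{-n})$ times a $2^{j+1}r$-bump of order $k$. We write it as a divergence. When $2^jr$ is small, this is done by successive integrations in a coordinate cube of comparable size. Otherwise we apply $\nabla\Delta^{-1}$. $\blacksquare$

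\begin{proposition}\label{rigid}
There is a constant $C$ such that, for all $N$ and $r\ge\eta$,
\[
\E|Y(\psi)|\le C,\qquad \E|\nu(f)|\le C
\]
for all $r$-bumps $\psi$ of order $4n$ and $f$ of order $6n$.
\end{proposition}

\noindent{\bf Proof.} Fix $N$, and let $U$ be the supremum of $\E|Y(\psi)|$ over all such $r$ and $\psi$. It is finite. By Proposition \ref{decomp}, $\E|\nu(f)|\le CU$. It remains to bound $U$ independently of $N$.

Let $A\ge4$ be a constant to be chosen. Put
\[
\theta=\zeta_{Ar},\qquad K^\theta(x,y)=\theta(x)\theta(y)K(x,y),\qquad h(x)=\int G(x,y)(1-\theta(y))\,d\nu(y).
\]
Split $1-\theta$ into dyadic pieces at scales $r'\ge Ar$. For $x\in B_{2r}$ and $j\ge1$, the corresponding piece of $r^j\nabla_x^jG(x,\cdot)$ is $O((r/r')^j)$ times a $4r'$-bump of order $6n$. Hence $\E\,r^j|\nabla^jh(x)|\le C_jU/A$. The Sobolev embedding $W^{n+1,1}\subset L^\infty$ on $B_{2r}$ then gives
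\begin{equation}\label{far}
\E\sup_{B_r}r^j|\nabla^jh|\le C_jU/A\qquad(j\ge1).
\end{equation}
Let $Y=Y(\psi)$ and $Y_0=\nu(\theta\xi_\psi)$, so that $Y-Y_0=r^{-n}\int\psi\cdot\nabla h\,d\omega$. Since $\psi$ is supported where $\theta=1$,
\begin{equation}\label{split}
\begin{split}
\partial_\psi H&=MY+\tfrac12\calB(L_\psi^\theta)+\nu(\psi\cdot\nabla h)\\
&=MY_0+\tfrac12\calB(L_\psi^\theta)+\sum_i(\psi\cdot\nabla h)(x_i).
\end{split}
\end{equation}
We have $\|L_\psi^\theta\|\le C_A$. So \eqref{local} gives $\E|\calB(L_\psi^\theta)|+\E Y_0^2\le C_AM$.

Put $\kappa=\vartheta(|\nu(\zeta_r)|/M)$. On the support of $\kappa$, the cap $B_r$ contains at most $CM$ points. By \eqref{local}, the event $\kappa\ne1$ has probability at most $C/M$. Take $F=\kappa\tanh Y_0$ in \eqref{ward}. Then $|\partial_\psi F|\le CM$, and \eqref{far} and \eqref{split} yield
\[
\E(\kappa Y_0\tanh Y_0)\le C_A+CU/A .
\]
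The Cauchy-Schwarz inequality gives $\E((1-\kappa)|Y_0|)\le C_A$, and \eqref{far} gives $\E|Y-Y_0|\le CU/A$. Since $|t|\le1+t\tanh t$, we conclude that
\[
U\le C_A+CU/A,
\]
with $C$ independent of $A$. It suffices to take $A\ge2C$. $\blacksquare$

\medskip
\noindent{\bf Proof of Theorem \ref{meso}.} The first assertion follows from Proposition \ref{rigid} when $\ell\ge\eta$. When $\ell<\eta$, it follows from $\E\sum|u_\ell(x_i)|\le CN\ell^n$.

For the second, apply Proposition \ref{decomp} to $u_{\ell_N}$ and discard the terms with $j>J$. This changes $\nu(u_{\ell_N})$ by $O(2^{-Jn})$ in $L^1$. It changes the norm $(\int Pu_{\ell_N}\,GPu_{\ell_N}\,d\omega)^{1/2}=(2\calE(u_1))^{1/2}$ by $O(2^{-Jn})$ as well. The remaining terms add up to $Y=Y(\psi)$ for a single field $\psi$, at scale $r=C_J\ell_N$. This field is supported in $B_{r/2}$, and for each $k$ it is a bounded multiple of an $r$-bump of order $k$. Put
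\[
v=r^{-n}\int\psi\cdot\nabla\xi_\psi\,d\omega=r^{-2n}\int\dv\psi\;G(\dv\psi)\,d\omega .
\]
The laws of $Y$ are tight. It suffices to show that, along any subsequence on which $v$ and the law of $Y$ converge, the limit law is Gaussian with mean zero and variance $\lim v/\beta$. We may then let $J\to\infty$.

Take $A=4$ in the definitions of $\theta$ and $h$. Let $\calX$ be the supremum of $|\nu(f)|$ over the $16r$-bumps $f$ of order $7n+1$. Expand $f$ in a Fourier series on a coordinate cube of side $Cr$, and multiply by a cutoff. Proposition \ref{rigid} then shows that $\E\calX\le C$. We now set
\[
\kappa=\vartheta(\calX/\sqrt M).
\]
Then $\kappa\to1$ in probability and $\E(\kappa\calX^2)\le C\sqrt M$. Also $|\partial_\psi\kappa|\le C\sqrt M$, because $B_r$ contains at most $C(M+\calX)$ points.

Let $0\le\Phi\in C_c^\infty(\R)$, and take $F=\kappa\Phi(Y)$ in \eqref{ward}. We have $\partial_\psi Y=Mv+O(\calX)$ and $\nu(\dv\psi)=O(\calX)$. By \eqref{far}, $\E(\kappa|\nu(\psi\cdot\nabla h)|)\le C\sqrt M$. Therefore \eqref{split} gives
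\begin{equation}\label{stein}
\E\big(v\Phi'(Y)-\beta Y\Phi(Y)\big)=\frac\beta2\Theta_N(L_\psi^\theta)+o(1),\qquad \Theta_N(K):=\frac{\E(F\calB(K))}M .
\end{equation}
We claim that $\Theta_N(L_\psi^\theta)\to0$.

Choose coordinates centered at $o$ in which $\omega$ is a multiple of Lebesgue measure and the metric is Euclidean at $o$. Dilate them by $1/r$, and call the new coordinates $y$. The ratio of the chordal distance to $r|y-y'|$ tends to $1$, locally and smoothly in the variables used to define $\calK$. After passing to a subsequence, $\E F$ converges, and $\psi$ converges smoothly to a field $\psi_\infty$ supported in $\Omega=\{|y|<3/4\}$.

For kernels supported in $\{|y|,|y'|\le9\}$, we have $|\Theta_N(K)|\le C\|K\|$ by \eqref{local}. If $K$ is also smooth across the diagonal, then $|\iint K\,d\nu\,d\nu|\le C_K\calX^2$, and so
\begin{equation}\label{smooth2}
\Theta_N(K)=-c\,\E F\int K(y,y)\,dy+O(M^{-1/2}).
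\end{equation}
Proposition \ref{compact} therefore gives a limit functional $\Theta$ along a further subsequence.

Let $T$ be a compactly supported diffeomorphism of $\Omega$ preserving Lebesgue measure. It induces a diffeomorphism of the sphere preserving $\omega$. By \eqref{invariance}, the negative part of $\calB(K_T)$ has expectation at most $2/\beta$. As $F$ is nonnegative and bounded, $\E(F\calB(K_T))\ge-C$. Moreover
\[
\calB(K_T)=\calB(K_T^\theta)+2\nu(h\circ T-h),
\]
and $\E(F|\nu(h\circ T-h)|)\le C\sqrt M$ by \eqref{far}. The kernels $K_T^\theta$ and $L_\psi^\theta$ converge in $\|\cdot\|$ to their Euclidean counterparts. Hence $\Theta$ satisfies \eqref{quasi} for the Euclidean metric. By Proposition \ref{shear} and \eqref{smooth2}, the limit of $\Theta_N(L_\psi^\theta)$ is a multiple of $\int\dv\psi_\infty\,dy=0$. This proves the claim.

By \eqref{stein}, the limit law $\lambda$ of $Y$ satisfies $(\lim v)\lambda'+\beta t\lambda=0$ in the sense of distributions on $\R$. So it is the required Gaussian. $\blacksquare$

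\section{Optimal Constants and Monotonicity}

We return to inequalities of the type \eqref{beckner} and \eqref{cg}. Put
\[
\alpha_N=\frac N{2n+\beta(N-1)} .
\]

\begin{theorem}\label{constants}
Let $n\ge2$ and $0<\beta<2n$. There is a constant $C=C(n,\beta)$ such that, for all $N\ge1$ and $u\in H^{n/2}(\Si^n)$,
\begin{equation}\label{ineq}
\log D_N(e^u)-N\int u\,d\omega\le\alpha_N\calE(u)+CN .
\end{equation}
For each $N$, the coefficient $\alpha_N$ cannot be lowered, whatever the additive constant.
\end{theorem}

The optimal constants thus increase from the value $\frac1{2n}$ in \eqref{beckner} to the value $\frac1\beta$ in Theorem \ref{main}. For $n=\beta=2$ we get $\alpha_2=\frac13$, as in \eqref{cg}. For $n=1$ and $\beta=2$, the formula for $\alpha_N$ does not depend on $N$. This accounts for the difference between the circle and the sphere observed in \cite{CG}.

\medskip
\noindent{\bf Proof.} By Fatou's lemma we may assume that $u$ is smooth. Let $\tau$ be a conformal map with Jacobian $J$, so that $|\tau x-\tau y|=(J(x)J(y))^{1/2n}|x-y|$. Put $\lambda=1+\beta(N-1)/2n$. The substitution
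\[
u\mapsto u\circ\tau+\lambda\log J
\]
preserves $D_N(e^u)$. It also preserves $N\int u\,d\omega+\alpha_N\calE(u)$, by the conformal invariance of \eqref{beckner} applied to $u/\lambda$. For $u=\lambda\log J$, both $\log D_N(e^u)$ and this last expression vanish, while $\calE(u)$ is unbounded as $\tau$ varies. This proves optimality.

Let $f\,d\omega$ be the law of one point under $\E_u$, with $\mu=\omega$. By the invariance just noted and Hersch's centering lemma, we may assume that $\int xf\,d\omega=0$. Put $f^*=\sup_sp_sf\ge1$, and define
\[
S=\int f\log f\,d\omega,\qquad S^*=\int f\log f^*d\omega,\qquad I=\int f\,Gf\,d\omega .
\]
Jensen's inequality and the $L\log L$ maximal theorem give
\[
S^*\le S+\log\int f^*d\omega\le S+\log(1+S)+C.
\]
Since $f$ is centered, each cap $\{y:x\cdot y>\frac12\}$ has mass at most $\frac23$. As $p_s\le2s^{-n}$, it follows that $p_sf\le\min\{f^*,\frac43s^{-n}+C\}$. Then \eqref{poisson} gives $nI\le\frac23S^*+C$. Because $\beta<2n$, these bounds imply
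\begin{equation}\label{entropy}
S-\frac\beta{2n}S^*\ge\Big(n-\frac\beta2\Big)I-C .
\end{equation}

Next we bound $\E_uH$ from below, adapting the method of Lieb, Solovej and Yngvason \cite{LSY}. For $a_i\ge0$ and $m\ge0$,
\[
\sum_{i\ne j}a_ia_j\ge2m\sum_ia_i-m^2-\sum_ia_i\min\{a_i,2m\}.
\]
Indeed, terms with $a_i\ge2m$ cancel on the right and may be dropped on the left, and what remains is $(\sum a_i-m)^2\ge0$. Take $a_i=p_{s'}(x_i,z)$ and $m=Np_{s'}f(z)$, where $(1-s')^2=1-s$. Taking expectations and integrating in $z$, we obtain
\[
\E_u\sum_{i\ne j}p_s(x_i,x_j)\ge N^2\int f\,p_sf\,d\omega-2N\int f\min\{s^{-n},Nf^*\}\,d\omega .
\]
We use this in \eqref{poisson} for $s\le\frac12$. For $s>\frac12$, we use instead that $p_s-1$ is positive definite and is $O(1-s)$ on the diagonal. The result is
\begin{equation}\label{LO}
2\,\E_uH\ge N^2I-\frac Nn(S^*+\log N)-CN .
\end{equation}

The Gibbs variational principle and the subadditivity of entropy give
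\[
\log\int e^{-\beta H+\sum u(x_i)}d\omega^{\otimes N}\le N\int uf\,d\omega-\beta\,\E_uH-NS .
\]
Combining this with \eqref{two}, \eqref{entropy} and \eqref{LO}, we get
\[
\log D_N(e^u)\le N\int uf\,d\omega-\frac{N^2}{2\alpha_N}I+CN .
\]
Finally, $\int u(f-1)\,d\omega\le(2\calE(u)I)^{1/2}$. Maximizing over $I\ge0$ gives \eqref{ineq}. $\blacksquare$

\begin{remark}\rm
Two features of Szeg\H o's theorem on the circle are not proved here.

1) Can the term $CN$ be removed from \eqref{ineq}? This is known for $N=1$ by \cite{Bec}, and for $n=\beta=2$ by \cite{B1}.

2) For $\beta=2$, does $\log D_N(e^u)-N\int u\,d\omega$ increase with $N$ in every dimension? By Theorem \ref{main}, a positive answer would bound every term by $\frac12\calE(u)$, with no additive constant.
\end{remark}

\end{document}
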